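\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title{On free subalgebras and finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The enveloping algebra of an infinite-dimensional graded Lie algebra of finite
depth contains a free associative algebra on two generators. Hence such a Lie
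algebra has exponential growth, and the associative form of the
Avramov--F\'elix conjecture holds. In characteristic zero the same alternative
is proved for right coideal subalgebras of connected graded Hopf algebras.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{depth} of a connected graded algebra $U$ over a field $\kk$ is the least
$m$ with $\Ext^m_U(\kk,U)\neq 0$. The depth of a graded Lie algebra is that of its
enveloping algebra. Algebras of finite global dimension and Artin--Schelter
Gorenstein algebras have finite depth. So do the homotopy Lie algebras of spaces
of finite Lusternik--Schnirelmann category and of local rings
(Y. F\'elix, S. Halperin, C. Jacobsson, C. L\"ofwall, and J.-C. Thomas \cite{FHJLT}).

L. Avramov and Y. F\'elix conjectured that such a homotopy Lie algebra, if
infinite-dimensional, contains a free Lie algebra on two generators
\cite{Av1, FHT1}. Only special cases are known, see \cite{Av1, BJ}. Two
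consequences have been proved in general by means of minimal models: the growth
is exponential \cite{FHT1, Av2, FHT4}, and the enveloping algebra is not
noetherian \cite{BH}. For an abstract infinite-dimensional graded Lie algebra,
F\'elix, Halperin, and Thomas proved exponential growth when the global
dimension is finite (\cite{FHT3}, see also T. Weigel \cite{We}). For finite depth
they obtained growth faster than every polynomial \cite{FHT2}, and exponential
growth remained open. The following theorem settles this problem.

\begin{theorem}\label{A}
Let $L=\bigoplus_{n\geq 1}L_n$ be a graded Lie algebra over any field, with all
$L_n$ finite-dimensional. If $\dim L=\infty$ and $L$ has finite depth, then the
enveloping algebra of the even part $L_{\ev}$ contains a free associative algebra
on two homogeneous generators. In particular $L_{\ev}$ has a finitely generated
graded subalgebra $E$ with $\limsup\,(\dim E_n)^{1/n}>1$.
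\end{theorem}

\begin{corollary}\label{B}
{\rm 1)} Let $X$ be a simply connected space of finite category whose rational
homology has finite type. Either $\dim \pi_*(X)\otimes\mathbf{Q}<\infty$, or
$H_*(\Omega X;\mathbf{Q})$ contains a free associative algebra on two homogeneous
generators.

{\rm 2)} Let $R$ be a commutative noetherian local ring with residue field $\kk$.
Either $R$ is a complete intersection, or $\Ext_R(\kk,\kk)$ contains a free
associative algebra on two homogeneous generators.
\end{corollary}

This is the Avramov--F\'elix conjecture with ``associative'' in place of
``Lie'', and to our knowledge it is new for finite complexes as well. We do not
show that the two generators can be taken in $L$, so the conjecture itself remains open.
The method also works without cocommutativity.

\begin{theorem}\label{C}
Let $H$ be a locally finite connected graded Hopf algebra over a field of
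characteristic zero, and let $U$ be a graded right coideal subalgebra of depth
$m<\infty$. Either $U$ has a PBW-basis with exactly $m$ generators, or $U$ contains a
free associative algebra on two homogeneous generators.
\end{theorem}

The starting point is V.K. Kharchenko's theorem \cite{Kh} that, in a character
Hopf algebra, PBW-generators of a right coideal subalgebra containing the
coradical can be made part of a system of PBW-generators of the whole algebra.
We apply this principle to subalgebras that begin in a high degree. For them it
says that the leading term of every element involves only new variables.
Elements taken from deeper and deeper subalgebras therefore have symbols that
form a regular sequence. When there are no free subalgebras, the Ore condition
provides such elements whose inversion contracts a prescribed finite part of the
resolution of $\kk$, and this makes the depth infinite. The use of Ore
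localization to kill homology goes back to S. Rosset \cite{Ro}, and the study of
depth through the ideals $L_{>n}$ to F\'elix, Halperin, and Thomas, see \cite{FHT2}.

\section{Preliminaries}

\subsection{Depth}
Throughout, $U=\bigoplus_{n\geq 0}U_n$ is a graded algebra with $U_0=\kk$ and
$\dim U_n<\infty$. We write $U^+$ for the ideal of elements of positive degree, and
$U^*$ for the graded dual, regarded as a right $U$-module. Let $P$ be a graded free
resolution of the left module $\kk$. Under the pairing
\begin{equation}\label{pair}
(U^*\otimes_UP_m)\times \Hom_U(P_m,U)\rightarrow\kk,\qquad
(\varphi\otimes p,\,c)\mapsto\varphi(c(p)),
\end{equation}
the homogeneous cochains of a given degree form the dual space of a homogeneous
component of $U^*\otimes_UP_m$. Hence $\depth U$, defined by the graded Ext groups,
is the least $m$ with $\Tor^U_m(U^*,\kk)\neq 0$. It does not change under extension
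of the ground field. An equality $\Tor_*=0$ always includes the index $0$.

\begin{lemma}\label{change}
{\rm 1)} Let $\overline U\neq0$ be a graded quotient algebra of $U$, and $N$ a right
$U$-module. If $\Tor^U_*(N,\overline U)=0$, then $\Tor^U_*(N,\kk)=0$.

{\rm 2)} If $z\in U^+$ is homogeneous, central, and not a zero divisor, then
$\depth U=\depth U/zU+1$.
\end{lemma}
\begin{proof}
Both parts follow from the spectral sequence
$$\Tor_p^{\overline U}(\Tor^U_q(N,\overline U),\kk)\Longrightarrow\Tor^U_{p+q}(N,\kk).$$
In 2) we take $N=U^*$ and $\overline U=U/zU$. The element $z$ acts on $U^*$ surjectively
with kernel $\overline U^*$. So $\Tor^U_q(U^*,\overline U)$ is a shift of $\overline U^*$
for $q=1$ and is zero otherwise.
\end{proof}

\subsection{Symbols and PBW-generators}
Suppose that $U$ has an exhaustive algebra filtration
$\kk=F_0\subseteq F_1\subseteq\cdots$ by graded subspaces. An element
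$u\in F_i\setminus F_{i-1}$ has \emph{order} $i$, and its image $\sigma(u)$ in
$F_i/F_{i-1}\subseteq\gr U$ is its \emph{symbol}. The algebra $\gr U$ is graded both by
degree and by order. An element that is homogeneous with respect to order is
called a \emph{form}.

If $\gr U$ is a polynomial algebra on a set $V$ of bihomogeneous elements, then
homogeneous representatives of $V$ are \emph{PBW-generators} of $U$: their ordered
monomials form a basis. The Hilbert series of $U$ is then
$\prod_{v\in V}(1-t^{\deg v})^{-1}$, and it determines the number of PBW-generators.

\begin{example}\label{lie}
Graded Lie algebras are taken with the sign rule and with the usual
additional axioms in characteristics $2$ and $3$, see \cite[Section 10.1]{Av2}. Thus
$L$ is a subspace of $U=U(L)$, closed under graded commutators and under squaring
of odd elements. The ordered monomials in a homogeneous basis of $L$, with odd
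elements occurring at most once, form a basis of $U$. In particular $U$ is a free
left and right module over $U(K)$ for each graded Lie subalgebra $K$. For the filtration
by the length of monomials we have
$$\gr U=S(L_{\ev})\otimes\Lambda(L_{\od}),$$
and the polynomial algebra $S(L_{\ev})$ is central in $\gr U$.
\end{example}

\begin{example}\label{hopf}
Let ${\rm char}\,\kk=0$, and let $H$ be a locally finite connected graded Hopf algebra
(here there is no sign rule). Filter $H$ by the coradical filtration. Then $\gr H$ is a
commutative Hopf algebra \cite[Theorem 11.2.5]{Sw}. By the Hopf--Leray theorem
\cite[Section 7]{MM} it is the polynomial algebra on any minimal set of
bihomogeneous generators. In particular $H$ is a domain.

A subalgebra $U$ is a \emph{right coideal subalgebra} if $\Delta(U)\subseteq U\otimes H$.
Left ones are defined symmetrically. If $U$ is a graded right (left) coideal
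subalgebra with the induced filtration, then $\gr U$ is a bigraded right (left)
coideal subalgebra of $\gr H$.
\end{example}

\subsection{The Ore condition}
A \emph{free pair} is a pair of homogeneous elements that freely generate a free
associative algebra. The next statement is the graded form of an observation of
A.V. Jategaonkar \cite{Ja}.

\begin{lemma}\label{ore}
A connected graded domain $B$ without free pairs is a left and right Ore domain.
\end{lemma}
\begin{proof}
Let $a,b\in B^+$ be nonzero and homogeneous. A nontrivial relation between them
has no constant term, so it can be written $ap+bq=0$. For a relation of minimal
length, the values of $p$ and $q$ in $B$ are not both zero. Hence $aB\cap bB\neq0$,
and symmetrically $Ba\cap Bb\neq0$. We may therefore invert all nonzero homogeneous
elements. The result is a $\mathbf Z$-graded division ring, that is, a division ring or a
skew Laurent polynomial ring over one. It is a noetherian domain, so it is an Ore
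domain, and so is $B$.
\end{proof}

\subsection{Microlocalization}
Let $U$ be filtered as above. A filtered left module $N=\bigcup_{i\in\mathbf Z}F_iN$ is
\emph{complete} if $N\rightarrow\varprojlim_{i\to-\infty} N/F_iN$ is bijective. The
module $U$ is complete. We need the algebraic microlocalization of A. van den Essen
\cite{vdE} and of M.J. Asensio, M. Van den Bergh, and F. Van Oystaeyen \cite{AVV}.

\begin{lemma}\label{micro}
To each central form $f\in\gr U$ that is not a zero divisor there corresponds an
algebra homomorphism $U\rightarrow U_f$ with the following properties.

{\rm 1)} Every $u\in U$ with $\sigma(u)=f$ becomes invertible in $U_f$.

{\rm 2)} For two such forms $f,g$ there is a canonical homomorphism
$U_f\rightarrow U_{fg}$. These homomorphisms are compatible with each other and with the
maps from $U$.

{\rm 3)} Let $N$ be a complete filtered $U$-module such that $f$ acts injectively on
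$\gr N$. Then $N$ is a $U$-submodule of a $U_f$-module $N_f$, and $N_f/N$ is a complete
filtered $U$-module with
$$\gr(N_f/N)=(\gr N)[f^{-1}]/\gr N.$$
\end{lemma}

We recall the construction. Let $\widetilde U=\bigoplus F_it^i$ be the Rees algebra, and
$\widetilde N$ the Rees module of $N$. In $\widetilde U/(t^n)$ let $T$ be the set of elements,
homogeneous in $t$, that reduce modulo $t$ to a power of $f$. Since $f$ is central,
$({\rm ad}\,s)^n=0$ for $s\in T$, and so $T$ is an Ore set. One takes the graded inverse
limits over $n$ of $T^{-1}(\widetilde U/(t^n))$ and $T^{-1}(\widetilde N/t^n\widetilde N)$
and then sets $t=1$. This gives $U_f$ and $N_f$. They are complete, with
$\gr U_f=(\gr U)[f^{-1}]$ and $\gr N_f=(\gr N)[f^{-1}]$. Properties 1) and 2) come from the
corresponding properties of Ore localization. In 3) the map $\gr N\rightarrow\gr N_f$ is
injective. Hence $N$ is a complete submodule of $N_f$ carrying the induced filtration,
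which gives the assertions about the quotient.

\section{Acyclic subalgebras}

\begin{definition}
A subalgebra $B\neq\kk$ of $U$ is \emph{acyclic} if $\Tor^U_*(Q,\kk)=0$ for every
algebra homomorphism $U\rightarrow Q$ under which all nonzero elements of $B$ become
invertible.
\end{definition}

The following criterion is common to both theorems. It requires no finiteness
condition on the resolution of $\kk$.

\begin{proposition}\label{crit}
Let $U$ be filtered so that $\gr U$ is a free module over a central polynomial
subalgebra $\kk[V]$, where $V$ consists of forms of positive order. Suppose that for
every finite $V'\subseteq V$ there is an acyclic subalgebra $B$ such that
\begin{equation}\label{new}
\sigma(b)\in\kk[V]\setminus V'\kk[V]\quad\hbox{for all nonzero } b\in B.
\end{equation}
Then $U$ has infinite depth.
\end{proposition}

Fix a homogeneous $U$-basis of the resolution $P$. A subcomplex is \emph{finite} if it is
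spanned over $U$ by finitely many basis elements. Every finite subset of $P$ lies in a
finite subcomplex. For such a subcomplex $P'$ we write $H^j(P',N)$ for the cohomology of
$\Hom_U(P',N)$. In the next two lemmas the hypotheses of the proposition are in force.

\begin{lemma}\label{step}
Let $P'$ be a finite subcomplex, and $V'\subseteq V$ a finite set. There exist a finite
subcomplex $P''\supseteq P'$ and a form $f\in\kk[V]\setminus V'\kk[V]$ of positive order
such that the restriction $H^*(P'',N)\rightarrow H^*(P',N)$ is zero for every left
$U_f$-module $N$.
\end{lemma}
\begin{proof}
Take $B$ as in (\ref{new}). The symbols of its nonzero elements are central and are
not zero divisors, so they form a multiplicatively closed set $\Sigma$. Let $Q$ be the
direct limit of the algebras $U_f$, $f\in\Sigma$, ordered by divisibility. By
Lemma \ref{micro} all nonzero elements of $B$ are invertible in $Q$. Hence the complex
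$Q\otimes_UP$ is exact in all homological degrees.

Since $Q\otimes_UP'$ is a bounded complex of free modules, its inclusion in
$Q\otimes_UP$ is null-homotopic. The homotopy has finitely many nonzero matrix entries,
so it takes values in $Q\otimes_UP''$ for a finite subcomplex $P''\supseteq P'$. These entries, and the
finitely many equations that they satisfy, come from one algebra $U_f$. As $B\neq\kk$, we
may replace $f$ with a multiple of positive order in $\Sigma$. Thus
$U_f\otimes_UP'\rightarrow U_f\otimes_UP''$ is null-homotopic, and it remains to apply
$\Hom_{U_f}(-,N)$.
\end{proof}

\begin{lemma}\label{reg}
Let $f_1,\ldots,f_r\in\kk[V]$ be forms of positive order. Suppose that each $f_i$ lies
outside the ideal generated by the variables that occur in $f_1,\ldots,f_{i-1}$. Then
any positive powers of $f_1,\ldots,f_r$, taken in any order, form a regular sequence on $\gr U$.
\end{lemma}
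\begin{proof}
Let $V'$ be the set of variables in $f_1,\ldots,f_{i-1}$. The ring
$\kk[V]/(f_1,\ldots,f_{i-1})$ is a polynomial ring in $V\setminus V'$ over
$\kk[V']/(f_1,\ldots,f_{i-1})$. As a polynomial in $V\setminus V'$, the form $f_i$ has a
coefficient with nonzero constant term. By homogeneity this coefficient is a
nonzero scalar. By McCoy's theorem a polynomial with an invertible coefficient is not a
zero divisor. So $f_1,\ldots,f_r$ is a regular sequence in $\kk[V]$. A regular sequence of
forms of positive order stays regular under permutations and under taking powers.
Finally, $\gr U$ is free over $\kk[V]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
Fix $m\geq0$ and a finite subcomplex $P^0$. Applying Lemma \ref{step} repeatedly, we find
finite subcomplexes $P^0\subseteq P^1\subseteq\cdots\subseteq P^{m+1}$ and forms
$f_1,\ldots,f_{m+1}$ as in Lemma \ref{reg} such that
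\begin{equation}\label{zero}
H^*(P^i,N)\rightarrow H^*(P^{i-1},N)\ \hbox{ is zero for every $U_{f_i}$-module } N.
\end{equation}
Define complete filtered $U$-modules by descending induction:
$$N_{m+1}=U,\qquad N_{i-1}=(N_i)_{f_i}/N_i,\quad 1\leq i\leq m+1.$$
To do this we must know that $f_i$ acts injectively on $\gr N_i$. If $f$ acts injectively
on a module $M$, then $M[f^{-1}]/M$ is the direct limit of the modules $M/f^aM$. Hence, by
Lemma \ref{micro}, $\gr N_i$ is an iterated direct limit of quotients
$\gr U/(f_{i+1}^{a_{i+1}},\ldots,f_{m+1}^{a_{m+1}})$. By Lemma \ref{reg} the form $f_i$ acts
injectively on each of them.

We claim that the restriction
\begin{equation}\label{ind}
H^{i-1}(P^i,N_i)\rightarrow H^{i-1}(P^0,N_i)
\end{equation}
is zero for $0\leq i\leq m+1$. For $i=0$ both groups vanish. Let $i>0$ and
$\alpha\in H^{i-1}(P^i,N_i)$. By (\ref{zero}) the image of $\alpha$ in
$H^{i-1}(P^{i-1},(N_i)_{f_i})$ is zero. So the restriction of $\alpha$ to $P^{i-1}$ equals
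$\delta\beta$, where $\beta\in H^{i-2}(P^{i-1},N_{i-1})$ and $\delta$ is the connecting map of
$$0\rightarrow N_i\rightarrow(N_i)_{f_i}\rightarrow N_{i-1}\rightarrow0.$$
By induction $\beta$ restricts to zero on $P^0$. Since $\delta$ commutes with restriction,
so does $\alpha$.

For $i=m+1$ the claim shows that every cocycle $P_m\rightarrow U$ becomes a coboundary on
$P^0$. It therefore pairs to zero, under (\ref{pair}), with every cycle in
$U^*\otimes_UP^0$. Each cycle of $U^*\otimes_UP$ lies in a complex of this kind, while a
nonzero homogeneous homology class pairs nontrivially with some cocycle. Thus
$\Tor^U_m(U^*,\kk)=0$ for all $m$.
\end{proof}

\section{Enveloping algebras}

In this section $L$ is an infinite-dimensional graded Lie algebra with
finite-dimensional components, and $U=U(L)$. If $K$ is a graded ideal of $L$, then $UK=KU$ and
$U/UK=U\otimes_{U(K)}\kk$. Since $U$ is free over $U(K)$, Lemma \ref{change} gives, for every right
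$U$-module $N$,
\begin{equation}\label{ideal}
\Tor^{U(K)}_*(N,\kk)=0\ \Longrightarrow\ \Tor^U_*(N,\kk)=0.
\end{equation}

When $L$ has odd elements, $U$ need not be a domain, and Lemma \ref{ore} is available
only for the even part. The next two lemmas show that this is enough.

\begin{lemma}\label{exterior}
Suppose that $K$ is a graded ideal of $L$ such that $\dim K_{\od}=\infty$ and $y^2=0$ for all
$y\in K_{\od}$. Then $L$ has infinite depth.
\end{lemma}
\begin{proof}
The space $K_{\od}$ is an abelian ideal of $K$, and it generates an exterior algebra
$\Lambda$. The algebra $U$ is free over each exterior subalgebra on finitely many
homogeneous elements of $K_{\od}$. Such a subalgebra is a Frobenius algebra, so $U^*$ is
free over it too. Passing to the direct limit we get $\Tor^\Lambda_j(U^*,\kk)=0$ for $j>0$.

The space $\Tor_0^\Lambda(U^*,\kk)$ is the graded dual of $\{u\in U\mid\Lambda^+u=0\}$. The latter
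is zero, because $U$ is free over $\Lambda$ and an exterior algebra on infinitely many generators
has zero socle. Now apply (\ref{ideal}) to $K_{\od}\subseteq K$ and then to $K\subseteq L$.
\end{proof}

\begin{lemma}\label{acyc}
Let $\kk$ be infinite, and let $K\neq0$ be a graded ideal of $L$. Suppose that either
$K_{\od}=0$, or $y^2\neq0$ for some $y\in K_{\od}$. If $B=U(K_{\ev})$ is an Ore domain, then
$B$ is an acyclic subalgebra of $U$.
\end{lemma}
\begin{proof}
In both cases $K_{\ev}\neq0$, so $B\neq\kk$. Let $\Gamma^p$ be the space of tensors in
$K_{\od}^{\otimes p}$ that are invariant under all permutations of the factors, taken without
signs. It is a $B$-module under the adjoint action, and $\Gamma^0=\kk$.

For a finite-dimensional subspace $W\subseteq K_{\od}$, the symmetric tensors in $W^{\otimes p}$
are dual to the homogeneous polynomials of degree $p$ on $W$. Since $\kk$ is infinite,
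they are spanned by the tensors $y^{\otimes p}$, where $y$ runs through any nonempty Zariski
open subset of $W$. Hence for $p>0$ the space $\Gamma^p$ is spanned by the tensors
$y^{\otimes p}$ with $y^2\neq0$. Here $y$ need not be homogeneous. The element $y^2$ belongs to
$K_{\ev}$ and commutes with $y$, so
\begin{equation}\label{tors}
y^2\cdot y^{\otimes p}=0.
\end{equation}
Thus each $\Gamma^p$, $p\geq0$, is spanned by elements that are annihilated by nonzero
elements of $B$.

Consider the complex of left $U(K)$-modules
\begin{equation}\label{kos}
\cdots\rightarrow U(K)\otimes_B\Gamma^2\rightarrow U(K)\otimes_B\Gamma^1\rightarrow
U(K)\otimes_B\Gamma^0\rightarrow\kk\rightarrow0.
\end{equation}
Its differential is the restriction of
$u\otimes(y_1\otimes\cdots\otimes y_p)\mapsto uy_1\otimes(y_2\otimes\cdots\otimes y_p)$. It is well
defined since $xy=[x,y]+yx$ for $x\in K_{\ev}$, and its square is zero by (\ref{tors}).
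Filter $U(K)$ by the number of odd factors. The successive quotients are the free right
$B$-modules $\Lambda^i(K_{\od})\otimes B$. So the complex associated with (\ref{kos}) is the
Koszul resolution $\Lambda(K_{\od})\otimes\Gamma^*$ of $\kk$ over the exterior algebra.
Therefore (\ref{kos}) is exact.

Let $U\rightarrow Q$ invert all nonzero elements of $B$. Then $Q$ is a right vector space over
the division ring of fractions of $B$, and so it is a flat right $B$-module. Moreover
$Q\otimes_B\Gamma^p=0$ for all $p$, by the spanning property above. Since $U(K)$ is free over $B$,
$$\Tor^{U(K)}_*(Q,U(K)\otimes_B\Gamma^p)=\Tor^B_*(Q,\Gamma^p)=0.$$
Now (\ref{kos}) gives $\Tor^{U(K)}_*(Q,\kk)=0$, and (\ref{ideal}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $U(L_{\ev})$ has no free pair. We show that the depth is infinite. Put
$K(n)=\bigoplus_{i>n}L_i$ and $B_n=U(K(n)_{\ev})$. By Lemma \ref{ore} all $B_n$ are Ore domains.
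This is the only consequence of our assumption that we use. It is preserved when $\kk$ is
replaced with a field of rational functions $\kk(\tau)$, so we may take $\kk$ infinite.

If Lemma \ref{exterior} applies to some $K(n)$, we are done. Otherwise either
$\dim L_{\od}<\infty$, or each $K(n)$ contains an odd element with nonzero square. In both cases
Lemma \ref{acyc} shows that $B_n$ is acyclic for all large $n$.

Let $V$ be a homogeneous basis of $L_{\ev}$. Its elements of degree greater than $n$ are
PBW-generators of $B_n$. So the symbol of a nonzero element of $B_n$ is a nonzero polynomial
in these variables only. Given a finite $V'\subseteq V$, condition (\ref{new}) therefore holds
for $B_n$ with $n$ large. By Example \ref{lie} and Proposition \ref{crit} the depth is infinite.

To prove the last assertion, choose a finitely generated graded subalgebra $E\subseteq L_{\ev}$
such that $U(E)$ contains a free pair $a,b$. The series $\prod_n(1-t^n)^{-\dim E_n}$ dominates
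$(1-t^{\deg a}-t^{\deg b})^{-1}$ coefficientwise. So it diverges at some $t\in(0,1)$, and
$\sum_n(\dim E_n)t^n$ diverges at the same point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
We have $H_*(\Omega X;\mathbf Q)=U(L_X)$ with $L_X=\pi_*(\Omega X)\otimes\mathbf Q$, see \cite{MM}.
Similarly $\Ext_R(\kk,\kk)=U(L_R)$ for a graded Lie algebra $L_R$, which is finite-dimensional
only if $R$ is a complete intersection \cite[Sections 7.3 and 10.2]{Av2}. By \cite{FHJLT} the
depth of $L_X$ is at most the category of $X$, and the depth of $L_R$ is at most the embedding
dimension of $R$. Theorem \ref{A} applies.
\end{proof}

\section{Right coideal subalgebras}

From now on ${\rm char}\,\kk=0$, and $H$ is as in Example \ref{hopf}. We prove
Theorem \ref{C} in the following equivalent form.

\begin{theorem}\label{D}
Let $U$ be a graded right coideal subalgebra of $H$ without free pairs. If
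$\depth U=m<\infty$, then $U$ has exactly $m$ PBW-generators.
\end{theorem}

Write $\gr H=\kk[X]$, where $X$ consists of bihomogeneous elements. Choose a well-ordering of
$X$ such that
\begin{equation}\label{tri}
\Delta(x)-x\otimes1-1\otimes x\in\kk[X_{<x}]\otimes\kk[X_{<x}],\qquad x\in X.
\end{equation}
Any ordering that refines the degree has this property. The property persists if one primitive
variable is moved to the first place. We compare two monomials by the exponent of the greatest
variable in which they differ. This is a well-ordering compatible with multiplication.

The next lemma is Kharchenko's extraction of thin elements \cite[Section 4]{Kh}, carried out in
$\gr H$. For other versions in connected Hopf algebras see G. Zhou \cite{Zho}.

\begin{lemma}\label{thin}
Let $C$ be a bigraded left or right coideal subalgebra of $\gr H$. There is a subset
$X_C\subseteq X$ such that the leading monomials of nonzero elements of $C$ are exactly the
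monomials in $X_C$. For $x\in X_C$ choose a bihomogeneous $c_x\in C$ with leading term $x$.
Then $C$ is the polynomial algebra on the elements $c_x$, and $\gr H$ is the polynomial
algebra over $C$ on $X\setminus X_C$.
\end{lemma}
\begin{proof}
By symmetry we may assume that $C$ is a right coideal. It follows from (\ref{tri}) that for
every monomial $w$
\begin{equation}\label{cop}
\Delta(w)=\sum_{w'w''=w}\binom{w}{w'}\,w'\otimes w''+\sum_{u'u''<w}\alpha_{u',u''}\,u'\otimes u''.
\end{equation}
Here $\binom{w}{w'}$ is a product of binomial coefficients, so it is nonzero in $\kk$.

Let $c\in C$ have the leading monomial $w=w'w''$, and let $\lambda$ be the functional that takes the
coefficient of $w''$. The element $({\rm id}\otimes\lambda)\Delta(c)$ belongs to $C$. By
(\ref{cop}) it is a nonzero multiple of $w'$ plus a combination of monomials $u'$ with $u'w''<w$.
Its leading monomial is therefore $w'$. So the set of leading monomials of $C$ is closed under
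taking divisors. It is also closed under products, which proves the first assertion.

Each $c_x-x$ is a polynomial in smaller variables. Hence, replacing $x$ with $c_x$ for all
$x\in X_C$, we obtain a new system of free generators of $\gr H$. Induction on the leading
monomial shows that the elements $c_x$ generate $C$.
\end{proof}

In particular $\gr U=\kk[V]$ for a set $V$ of bihomogeneous elements, so $U$ has PBW-generators.
We now construct substitutes for the ideals $K(n)$ of Section 4. The graded dual Hopf algebra
$H^*$ acts on $H$ by $\varphi\rightharpoonup h=\sum h_{(1)}\varphi(h_{(2)})$. This action preserves
$U$, and
\begin{equation}\label{modalg}
\varphi\rightharpoonup(hh')=\sum(\varphi_{(1)}\rightharpoonup h)(\varphi_{(2)}\rightharpoonup h').
\end{equation}
We give the functionals on $H_i$ the degree $i$. They lower the degree by $i$. Let $\Phi(n)$ be the
subalgebra of $H^*$ generated by the functionals of degree at most $n$. It is a graded Hopf
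subalgebra. Put
$$K_n=\{h\in H\mid\Phi(n)^+\rightharpoonup h=0\},\qquad B_n=U\cap K_n.$$
By (\ref{modalg}) these are graded subalgebras.

\begin{lemma}\label{deep}
The symbol of a nonzero element of $K_n$ does not belong to the ideal $J_n$ of $\gr H$ generated
by the homogeneous elements of degrees $1,\ldots,n$.
\end{lemma}
\begin{proof}
We have $\Delta(\varphi\rightharpoonup h)=\sum h_{(1)}\otimes(\varphi\rightharpoonup h_{(2)})$, so
$K_n$ is a left coideal subalgebra. If $h$ and $\varphi$ have the same degree, then
$\varphi\rightharpoonup h=\varphi(h)$. Hence $K_n$ has no nonzero elements of degrees $1,\ldots,n$.

Apply Lemma \ref{thin} to $C=\gr K_n$. All variables in $X_C$ have degree greater than $n$. So the
leading monomial of a nonzero element of $C$ contains no variable of degree at most $n$. But $J_n$
is spanned by the monomials that do contain such a variable.
\end{proof}

\begin{lemma}\label{acyc2}
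If $B_n\neq\kk$ and $B_n$ is an Ore domain, then $B_n$ is an acyclic subalgebra of $U$.
\end{lemma}
\begin{proof}
Write $B=B_n$ and $\Phi=\Phi(n)$. By (\ref{modalg}) the algebra $\Phi$ acts on $U$ by endomorphisms
of $B$-bimodules. Let $U^{(i)}$ be the sub-bimodule of elements annihilated by all homogeneous
$\varphi\in\Phi$ of degree greater than $i$. Then $U^{(-1)}=0$ and $U=\bigcup_iU^{(i)}$. Let
$\varphi_1,\ldots,\varphi_d$ be a basis of the component of degree $i$ of $\Phi$. The map
$$u\mapsto(\varphi_1\rightharpoonup u,\ldots,\varphi_d\rightharpoonup u)$$
sends $U^{(i)}$ into $B^d$ and has kernel $U^{(i-1)}$. Therefore each $U^{(i)}$ has finite rank as a
left module over the Ore domain $B$.

Let $S=B\setminus\{0\}$ and $s\in S$. Right multiplication by $s$ is an injective endomorphism of
the left $B$-module $U^{(i)}$, so $U^{(i)}/U^{(i)}s$ has rank zero. Thus for each $u\in U$ there is
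$s'\in S$ with $s'u\in Us$. This means that $S$ is a left Ore set in the domain $U$.

The ring $S^{-1}U$ is flat as a right $U$-module. Also $S^{-1}U\otimes_U\kk=0$, since $S$ meets
$U^+$. Hence $S^{-1}U\otimes_UP$ is an exact complex of free modules, bounded below, and so it is
contractible. A homomorphism $U\rightarrow Q$ that inverts $S$ factors through $S^{-1}U$. So
$Q\otimes_UP$ is contractible as well.
\end{proof}

\begin{lemma}\label{central}
Let $z\neq0$ be a homogeneous central primitive element of $H$. If $U\cap zH\neq0$, then $z\in U$
and $U\cap zH=zU$.
\end{lemma}
\begin{proof}
The symbol $\sigma(z)$ is primitive and has order $1$. So we may include it in $X$ as the smallest
variable. Apply Lemma \ref{thin} to $C=\gr U$.

Let $0\neq zh\in U$. The leading monomial of $\sigma(z)\sigma(h)\in C$ is divisible by $\sigma(z)$,
so $\sigma(z)\in X_C$. A bihomogeneous element with leading term $\sigma(z)$ equals $\sigma(z)$.
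Thus $\sigma(z)\in\gr U$, which means that $z\in U+\kk=U$.

Since $\gr H$ is a polynomial algebra over $C$, the relation $\sigma(z)\sigma(h)\in C$ now implies
$\sigma(h)\in C$. Subtracting from $h$ an element of $U$ with the same symbol and using induction on
the order, we get $h\in U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
We use induction on $m$, for all pairs $U\subseteq H$ at once. The statement is clear for $U=\kk$,
so let $U\neq\kk$. By Zorn's lemma there is a graded Hopf ideal of $H$ that is maximal among those
meeting $U$ trivially. Passing to the quotient by this ideal does not change the graded algebra
$U$. In particular it does not change the number of PBW-generators, which is determined by the
Hilbert series. So we may assume that
\begin{equation}\label{min}
U\cap I\neq0\ \hbox{ for every nonzero graded Hopf ideal $I$ of } H.
\end{equation}
Let $I_n\subseteq H$ be the common kernel of all functionals in $\Phi(n)$. It is a graded Hopf ideal.

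\smallskip
\emph{Case} 1. Suppose that $I_n\neq0$ for all $n$. By (\ref{min}) the graded space $U\cap I_n$ is
nonzero. It is stable under $\Phi(n)$, because $\psi(\varphi\rightharpoonup h)=(\psi\varphi)(h)$.
A nonzero homogeneous element of least degree in this space lies in $U^+$ and is annihilated by
$\Phi(n)^+$. Hence $B_n\neq\kk$. By Lemmas \ref{ore} and \ref{acyc2} every $B_n$ is acyclic.

Recall that $\gr U=\kk[V]$. For a finite $V'\subseteq V$ we have $V'\kk[V]\subseteq J_n$ when $n$ is
large. By Lemma \ref{deep} the subalgebra $B_n$ then satisfies (\ref{new}).
Proposition \ref{crit} shows that $U$ has infinite depth, so this case does not occur.

\smallskip
\emph{Case} 2. Suppose that $I_n=0$ for some $n$. A product of two functionals of positive degree
vanishes on primitive elements. So a primitive element of degree greater than $n$ belongs to $I_n$
and is zero. Since $H\neq\kk$, we can choose a nonzero homogeneous primitive element $z$ of greatest
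degree.

The element $z$ is central. Otherwise take a homogeneous $h$ of least degree with $[z,h]\neq0$.
Then $\Delta([z,h])=[z\otimes1+1\otimes z,\Delta(h)]$ shows that $[z,h]$ is primitive, and its degree
exceeds that of $z$.

Now $zH$ is a nonzero graded Hopf ideal. By (\ref{min}) and Lemma \ref{central} we have $z\in U$, and
$\overline U=U/zU$ is a graded right coideal subalgebra of $H/zH$. It has no free pair, since a free
pair would lift to $U$. By Lemma \ref{change} we have $m\geq1$ and $\depth\overline U=m-1$. By
induction $\overline U$ has $m-1$ PBW-generators. The Hilbert series of $U$ is that of $\overline U$
divided by $1-t^{\deg z}$. Hence $U$ has $m$ PBW-generators. This proves Theorems \ref{D} and \ref{C}.
\end{proof}

\begin{corollary}
A noetherian connected graded Hopf algebra over a field of characteristic zero is Artin--Schelter
Gorenstein if and only if it has finite Gelfand--Kirillov dimension.
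\end{corollary}
\begin{proof}
A noetherian connected graded algebra has subexponential growth \cite{SZ}, so it has no free pair.
If it is Artin--Schelter Gorenstein, then its depth is finite, and Theorem \ref{D} gives finitely many
PBW-generators. Conversely, a connected Hopf algebra of finite Gelfand--Kirillov dimension in
characteristic zero is Artin--Schelter regular (G. Zhuang \cite{Zhu}).
\end{proof}

Thus, for connected graded Hopf algebras in characteristic zero, the Brown--Goodearl conjecture
\cite{BG} (noetherian implies Gorenstein) is equivalent to the Brown--Stafford conjecture
\cite{BS, AHV} (noetherian implies finite Gelfand--Kirillov dimension).

\end{document}
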